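\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\B{\mathbb B}
\def\cO{\mathcal O}\def\cS{\mathcal S}\def\cE{\mathcal E}\def\cM{\mathcal M}\def\cK{\mathcal K}
\def\va{\mathbf a}\def\vb{\mathbf b}\def\vi{\mathbf i}\def\vk{\mathbf k}\def\vw{\mathbf w}\def\ve{\mathbf e}
\def\Per{{\rm Per}}\def\la{\langle}\def\ra{\rangle}

\begin{document}
\title{The classification of annular solutions to the partitioning problem in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the embedded free boundary annuli of constant mean curvature $H>0$ in the unit ball. Each of them is rotational, or is foliated by spherical curvature lines and has a prismatic symmetry group. Non-rotational examples exist for all $H\in(0,3/8]$ and all $H>1/\sqrt3$, but not for $H$ in an interval ending at $1/\sqrt3$. This settles two problems of Cerezo, Fern\'andez and Mira.
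\end{abstract}
\maketitle

\section{Introduction}

A surface that separates the unit ball $\B^3$ is stationary for area under a volume constraint when it has constant mean curvature $H$ and meets $\partial\B^3$ at a right angle. Nitsche \cite{N} showed that the disks with this property are totally umbilical, and asserted that the annuli are rotational. Immersed counterexamples are due to Wente \cite{W2} and, for $H=0$, to Fern\'andez, Hauswirth and Mira \cite{FHM}. For the rotational examples see \cite{LS}.

Embedded counterexamples were found by Cerezo, Fern\'andez and Mira \cite{CFM}, and extended to other space forms in \cite{CFM2}. For each $n\ge2$ they obtained a short arc of annuli with symmetry group $D_n\times\Z_2$ that bifurcates from a nodoid. They asked whether every embedded free boundary CMC annulus has a family of spherical curvature lines, and whether non-rotational ones exist for every $H>0$. The case $H=0$ is now understood: the critical catenoid is the only embedded example, by Parise and Zhu \cite{PZ} and by independent work of Chodosh and Gianocca described there. We treat all $H>0$. Embedded will always mean properly embedded.

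\begin{theorem}\label{A}
Up to similarity, the non-rotational embedded free boundary annuli in $\B^3$ with constant mean curvature $H>0$ are exactly the annuli $\mathbb A(\alpha,\beta,\gamma)$ of Definition \ref{def} with $\alpha>1$.

In particular, every embedded free boundary CMC annulus in $\B^3$ has a family of spherical curvature lines. If it is not rotational, its symmetry group is prismatic of order $4n$ for some $n\geq2$.
\end{theorem}

\begin{theorem}\label{B}
Let $\mathcal H_n$ be the set of mean curvatures of the embedded free boundary CMC annuli in $\B^3$ whose symmetry group has order $4n$. There is a constant $H_*<1/\sqrt3$ such that
$$(0,\tfrac38]\subset\mathcal H_2\subset(0,H_*],\qquad
\big(\cot\tfrac\pi n,\tfrac{n-1}2\big]\subset\mathcal H_n\subset\big(\cot\tfrac\pi n,\infty\big)\quad(n\ge3).$$
Hence non-rotational examples exist for all $H\in(0,3/8]\cup(1/\sqrt3,\infty)$, and for no $H\in(H_*,1/\sqrt3]$.
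\end{theorem}

So the first question has a positive answer and the second a negative one. Theorem \ref{A} is the free boundary counterpart of the classification of embedded CMC tori in $\mathbb S^3$ by Brendle \cite{B} and Andrews and Li \cite{AL}. The number $\cot(\pi/n)$ is the mean curvature of a necklace of $n$ tangent spherical caps. Necklaces also arise as limits of the Serrin domains of \cite{CFM3}.

Our starting point is the theorem of Kilian and Smith \cite{KS} that free boundary CMC annuli are of finite type in the sense of Pinkall and Sterling \cite{PS}. Lemma \ref{kill} is a form of the Sklyanin boundary symmetry used in \cite{KS,S}. From Hauswirth, Kilian and Schmidt \cite{HKS} we take the principle that isospectral deformations preserve mean convex Alexandrov embeddedness. We do not deform the spectral curve, as they do. Instead we extremize the conformal factor at a boundary point over the isospectral family. This produces an annulus with a plane of symmetry, and the spectral genus can be read off along one planar curve.

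Section 2 recalls the examples. Sections 3 and 4 develop the deformation and the reduction to a planar curve. Sections 5 and 6 deal with the two signs of the Hopf differential. Section 7 contains estimates for the examples, and Section 8 the proofs of the theorems. Section 9 lists what remains open.

\section{The annuli with spherical curvature lines}

We normalize $H=1/2$ and work in a ball bounded by the sphere $\mathbb S_R$ of radius $R$ about the origin. The corresponding mean curvature in $\B^3$ is $R/2$. The metric of an immersion $\psi$ is written $X^2(du^2+dv^2)$ with $X=e^\omega$, and $(e_1,e_2,N)$ is the frame with $e_1=\psi_u/X$, $e_2=\psi_v/X$. We put $\vi=(1,0,0)$ and $\vk=(0,0,1)$.

We recall the construction in \cite{CFM}, which builds on Wente \cite{W1}. For $\alpha,\beta\ge1$ and $\gamma>1$, let $2A=\alpha+1/\alpha$, $2B=\beta+1/\beta$, $2C=\gamma-1/\gamma$, and solve
\begin{equation}\label{yz}
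y''=-Vy,\qquad z''=(1-V)z,\qquad V=AB-C^2+2(y^2-z^2),
\end{equation}
with $y(0)=z(0)=0$, $2y'(0)=(A+B)C$ and $2z'(0)=(B-A)\sqrt{1+C^2}$. There is a surface $\psi(u,v)$ with $H=1/2$ and principal curvatures $\cosh\omega/X$, $\sinh\omega/X$, determined by $\omega_u=y\cosh\omega+z\sinh\omega$ and
\begin{equation}\label{quartic}
4X_v^2=-(X^2-2AX/\gamma+\gamma^{-2})(X^2+2B\gamma X+\gamma^2)\quad\text{on }u=0,
\end{equation}
where $X(0,\cdot)$ oscillates between its minimum $X(0,0)=1/(\alpha\gamma)$ and $\alpha/\gamma$. We use the following results from \cite[Sections 2--5]{CFM}.

\begin{enumerate}
\item[(F1)] The curve $u=0$ lies in the symmetry plane $x_3=0$, and $v=0$ lies in a vertical symmetry plane. Over a period $2\sigma$ of $X(0,\cdot)$ the frame rotates by $2\pi\Per$, where $\Per\in(-1,0)$ is analytic. The level sets of $\Per$ are analytic graphs $\gamma=\gamma(\alpha,\beta)$. For $\alpha=1$ the surface is a nodoid, $\sigma=2\pi(4C^2+2B+2)^{-1/2}$ and $\Per=-\sigma C/\pi$.
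\item[(F2)] Each $v$-curve lies on a sphere with center $\hat c=\psi-e_1/y+(1-z/y)N$. The centers lie on the $x_3$-axis, and $\hat c'=y'(0)y^{-2}\vk$.
\item[(F3)] $y$ has a first positive zero $u_1$, and $z$ has no zero in $(0,u_1]$ unless $z\equiv0$. There is a unique $u^*\in(0,u_1)$ with $\hat c(u^*)=0$, analytic in the parameters.
\item[(F4)] $y^2=(s-1)(1-t)$ and $z^2=-st$ for some $s\in[1,1+C^2]$ and $t\le0$. So $y^2-z^2\le C^2$, and $y^2\le C^2(1+C^2)$ wherever $y=z$.
\end{enumerate}
Differentiating $\hat c$ and using $z'y-zy'=\int_0^uyz$, we get
\begin{equation}\label{vert}
y'(0)\la e_1,\vk\ra=y'+y^2\sinh\omega+yz\cosh\omega,\qquad
y'(0)\la N,\vk\ra=-y\cosh\omega-\int_0^uyz.
\end{equation}

\begin{definition}\label{def}
For $n\ge2$, let $\cS_n$ be the set of $(\alpha,\beta,\gamma)$ with $\Per=-1/n$ and $y(u^*)=z(u^*)$. For such parameters, $\mathbb A(\alpha,\beta,\gamma)$ is the restriction of $\psi$ to $[-u^*,u^*]\times\R/2n\sigma\Z$.
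\end{definition}

By \cite[Proposition 5.7]{CFM}, this immersed annulus meets $\mathbb S_R$ orthogonally along its boundary, with $R=1/y(u^*)$. If $\alpha>1$, its symmetry group is prismatic of order $4n$.

\section{Isospectral deformations}

Let $\psi:\Sigma\to\R^3$ be an immersed annulus with $H=1/2$ that meets $\mathbb S_R$ orthogonally, from the inside, along $\partial\Sigma$. Its Hopf differential is real along $\partial\Sigma$ and is not zero. So we can take $\Sigma=[-L,L]\times\R/T\Z$ and $2II=I+\epsilon(du^2-dv^2)$ with $\epsilon=\pm1$. Then
$$\Delta\omega+\sinh\omega\cosh\omega=0,\qquad 2\omega_u=\pm\kappa X\ \text{ on }u=\pm L,\qquad \kappa:=2/R.$$
We say that $\Sigma$ is of \emph{nodoid type} if $\epsilon=1$, and of \emph{unduloid type} if $\epsilon=-1$.

\subsection{Polynomial Killing fields}
Write $\lambda=e^{i\varphi}\in\C^*$, $c=\cos\varphi$, $s=\sin\varphi$, and
$$\vb=(c,s,0),\qquad K=\sqrt{1+\kappa^2},\qquad D=K^2-c^2.$$
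The sinh-Gordon equation is the compatibility condition of
\begin{equation}\label{lax}
dP=\vw\times P,\qquad \vw=\big(\tfrac12\vk\times(X\vi+\vb/X)+\omega_v\vk\big)du+\big(\tfrac12(\vb/X-X\vi)-\omega_u\vk\big)dv.
\end{equation}
For $\lambda=\epsilon$ its solutions are the coordinates of constant vectors in the frame $(e_1,e_2,N)$. By \cite{KS}, a free boundary CMC annulus in a ball is of \emph{finite type}: \eqref{lax} has a non-zero solution that is a Laurent polynomial in $\lambda$. All annuli below are of finite type.

Let $\cE_m$ be the set of Laurent polynomials $P$, real on $|\lambda|=1$, of the form
$$2^m(P_1+iP_2)=X\lambda^{-m}+\dots-X^{-1}\lambda^{m+1},\qquad 2^mP_3=2(\omega_u+i\omega_v)\lambda^m+\text{lower powers},$$
for some numbers $X>0$, $\omega_u$, $\omega_v$. Reading these numbers from $P$ turns \eqref{lax} into two commuting vector fields on $\cE_m$, whose joint orbits solve the sinh-Gordon equation \cite{PS,BFPP}. The level sets of $P\cdot P$ in $\cE_m$ are compact.

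For $\mu\in\R$ put $\va=(1,0,\mu)$, and let $\cM_\mu\subset\cE_m$ consist of the elements
$$P=g\,\va+b\,\vb+f\,\va\times\vb,\qquad g,b,f\in\R[c].$$
Along a $v$-curve on which $2\omega_u=\mu X$, equation \eqref{lax} reads
\begin{equation}\label{bd}
2g_v=(1/X-cX)f,\qquad 2b_v=((1+\mu^2)X-c/X)f,\qquad 2f_v=-g/X-Xb.
\end{equation}
So the $v$-flow preserves $\cM_\mu$. For $\mu=\pm\kappa$ we have
\begin{equation}\label{q}
q(c):=P\cdot P=\eta^2+D(f^2+g^2),\qquad \eta:=b+cg.
\end{equation}

\begin{lemma}\label{kill}
There are $m\ge0$ and a solution $P:\Sigma\to\cE_m$ of \eqref{lax}, with no zeros for $\lambda\in\C^*$, such that $P(\pm L,v)\in\cM_{\pm\kappa}$. Moreover, $q=-2c^{2m+1}+\cdots$ is positive on $(-K,K)$. If $m=0$, then $\Sigma$ is rotational.
\end{lemma}

\begin{proof}
Comparing top coefficients in \eqref{bd} shows that a polynomial solution of degree $m$ is a constant multiple of one with
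\begin{equation}\label{lead}
g=Xc^m+\cdots,\qquad b=-X^{-1}c^m+\cdots,\qquad f=-2\omega_vc^{m-1}+\cdots.
\end{equation}
By division, all solutions that are rational in $\lambda$ are scalar multiples of the one of least degree. That one is therefore real and periodic, and its entries have no common zero. It exists on each boundary curve because $\Sigma$ is of finite type. Call the resulting vectors $P^\pm$. They have no zeros. This is clear where $D\ne0$. If $D=0$, a zero at $\lambda$ gives by reality a zero at $1/\lambda$, and then $g=b=f=0$.

Extend $P^\pm$ to $\Sigma$ by \eqref{lax}. By \eqref{lead} and uniqueness in the Cauchy problem for $\omega$, each extension is an orbit in some $\cE_m$. Both are rational multiples of one Laurent polynomial solution. Their ratio has no zeros or poles in $\C^*$ and is real on $|\lambda|=1$. It is thus a constant, equal to $1$ by the normalization. The remaining claims follow from \eqref{q} and \eqref{lead}.
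\end{proof}

The holonomy of \eqref{lax} over a period in $v$ is a complex rotation about $P$. Denote its angle by $p$. Then $\cos p$ is entire in $c$, and $\partial_\varphi p=\oint\partial_\varphi\vw\cdot P/\sqrt q$. Since $2(\va\cdot P)_v=Df/X$, we have $\oint f\,dv/X=0$. So, up to sign,
\begin{equation}\label{dp}
dp=\frac{\cK(c)\,dc}{\sqrt q},\qquad \cK(c)=\oint\frac{g}{2X}\,dv.
\end{equation}
The polynomial $\cK$ has degree $m$ and positive leading coefficient. At a root of $q$ the holonomy fixes a null vector, so $p\in2\pi\Z$. Hence $\cK$ has a zero in each \emph{gap}, that is, in each bounded component of $\{q<0\}\subset\R$. Finally, the skew part of the holonomy is a holomorphic multiple of $P\times{}$. Therefore:
\begin{enumerate}
\item[(O)] At a root of $q$, the order of $1-\cos p$ is at least that of $q$. If the orders agree, the holonomy is not the identity.
\end{enumerate}

\subsection{The deformation}
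Fix $\varphi_0\in(0,\pi)$, write $P_0=P(\varphi_0)$, and let
$$Q_{\varphi_0}=\cot\tfrac{\varphi-\varphi_0}2\,P_0+\vk\times P_0.$$
The field $\dot P=Q_{\varphi_0}\times P$ is tangent to $\cE_m$, preserves $P\cdot P$, and gives $\dot\omega=P_0\cdot\vk$. From the identity $\cot\frac{\varphi-\varphi_0}2\,(\vb-\vb_0)=\vk\times(\vb+\vb_0)$ one finds that $dQ_{\varphi_0}+Q_{\varphi_0}\times\vw$ is the variation of $\vw$ induced by $\dot\omega$. So this field commutes with the $u$- and $v$-flows, and $\vw+Q_{\varphi_0}d\tau$ is flat, where $\tau$ is the flow parameter.

Let $Z_{c_0}$ be the field defined by $Q=(Q_{\varphi_0}-Q_{-\varphi_0})/(2\sin\varphi_0)$, with $c_0=\cos\varphi_0$. Since $\cot\frac{\varphi\mp\varphi_0}2=\frac{s\pm\sin\varphi_0}{c_0-c}$, on $\cM_\mu$ we have
\begin{equation}\label{Q}
Q=\frac{g(c_0)\va+b(c_0)\vb+f(c_0)\va\times\vb}{c_0-c},\qquad\dot\omega=f(c_0).
\end{equation}
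Thus $Z_{c_0}$ is tangent to $\cM_\mu$. Its flow preserves both boundary conditions, the period $T$ and the conjugacy class of the holonomy.

In frame coordinates $d\psi=2\partial_\varphi\vw+2\vw\times\vk$ at $\lambda=\epsilon$. So $\psi$ moves with the periodic velocity $2\partial_\varphi Q+2Q\times\vk$. The center $\psi-2e_1/\mu$ of either boundary sphere, $\mu=\pm\kappa$, has velocity $2\partial_\varphi Q-2\va\times Q/\mu$. This vanishes by \eqref{Q}, because $\partial_\varphi\vb=\va\times\vb/\mu$ when $s=0$. The deformed annuli therefore still meet $\mathbb S_R$ orthogonally.

Let $\cO$ be the closure of the orbit of $P$ under the flows of linear combinations of the $Z_{c_0}$. It is a compact connected family of immersed annuli with the same $q$ and the same $\cos p$. We call $\cO$ \emph{regular} if none of its elements has a zero in $\C^*$.

\subsection{Fillings}
A \emph{filling} of $\Sigma$ is a compact connected $3$-manifold $\Omega$, with $\partial\Omega=\Sigma\cup W$ and corners along $\partial\Sigma$, together with an immersion into $\R^3$ that extends $\psi$. We require that $N$ points into $\Omega$, and that $W$ is mapped to $\mathbb S_R$ with $\Omega$ on the inner side. An embedded annulus has a filling.

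\begin{lemma}\label{fill}
If $\Sigma$ has a filling, so does every member of $\cO$. Fillings are unique.
\end{lemma}

\begin{proof}
Choose immersed collars $\Sigma\times[-\delta,\delta]\to\R^3$, continuous on $\cO$, that send $\partial\Sigma\times[-\delta,\delta]$ to $\mathbb S_R$. If the inner half of the collar embeds in a filling, then pushing $\Sigma$ within the collar fills all members in a neighborhood of uniform size. So it suffices to find one $\delta$ that works for all fillings. If there were none, two distinct sheets of $\partial\Omega$ would approach each other through $\Omega$ along a sequence of fillings. The sheets have bounded curvature and do not cross. In the limit they are tangent and ordered, with opposite inner normals, over a disk or, at $\mathbb S_R$, a half-disk. Comparing second fundamental forms contradicts the positivity of both mean curvatures.

Given two fillings, let $Z$ be the component of $\Omega_1\times_{\R^3}\Omega_2$ that contains the diagonal copy of $\Sigma$. Call a point of $Z\setminus\Sigma$ \emph{bad} if it lies over $\Sigma$ in some factor, or over $W$ in only one. The bad set is compact. Suppose it is non-empty, and take a shortest path to it from $\Sigma$. This path is a segment, because $W$ is convex. Neither end lies over $\partial\Sigma$, since moving that end into $\Sigma$ would shorten it. So it joins two strictly mean convex sheets orthogonally, and Frankel's second variation argument shortens it. Hence there are no bad points. The projections $Z\to\Omega_i$ are then coverings with one sheet over $\Sigma$.
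\end{proof}

\section{Symmetries and planar curvature lines}

In this section $\Sigma$ has a filling, $m\ge1$, and $\cO$ is regular.

\begin{proposition}\label{sym}
There are two members of $\cO$ that are symmetric with respect to a plane containing $\Gamma=\{v=0\}$ and have the following property. At $(L,0)$ the polynomial $g$ has $m$ simple real zeros, and between them $\rho=-b/g$ has positive derivative for one member and negative derivative for the other.
\end{proposition}

We call them the \emph{increasing} and the \emph{decreasing} annulus.

\begin{proof}
Minimize or maximize $\omega(L,0)$ over $\cO$. By \eqref{Q}, $f\equiv0$ at $(L,0)$. So $P(L,0)$ is fixed by $P(\lambda)\mapsto{\rm diag}(1,-1,1)P(1/\lambda)$. This involution preserves the $u$-flow and reverses the $v$-flow, which gives the symmetry. Again by \eqref{Q}, the second derivative of $\omega(L,0)$ along $\sum t_iZ_{c_i}$ is
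$$\sum t_it_j\frac{g(c_j)b(c_i)-b(c_j)g(c_i)}{c_j-c_i}.$$
Thus the Bezoutian of $g$ and $b$ is semidefinite. It is definite because $g$ and $b$ are coprime. Hermite's interlacing theorem gives the conclusion.
\end{proof}

By Lemma \ref{fill} the reflection extends to $\Omega$. Let $\Pi$ be the component of its fixed set that contains $\Gamma$. It is a flat surface, bounded by symmetry curves of $\Sigma$ and by great circle arcs, which meet at right angles.

Along $\Gamma$ we have $P=(g+cb,sb,h)$ with $g,b,h\in\R[c]$, and the leading terms of $g,b$ are as in \eqref{lead}. From now on we represent $P$ by $(g,b,h)$. Use the parameter $t\in[t_-,t_+]$ with $dt=\cosh\omega\,du$, and put $a=X/(2\cosh\omega)\in(0,1)$ and $\bar a=1-a$. Then
\begin{equation}\label{line}
g'=ah,\qquad b'=\bar ah,\qquad h'=-(g+b)+(1-c)(\bar ag+ab),
\end{equation}
with $h=\pm\kappa g$ at $t_\pm$, and $q=g^2+2cgb+b^2+h^2=\eta^2+h^2-(c^2-1)g^2$. The adjoint system is
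\begin{equation}\label{adj}
S_1'=(a+c\bar a)S_3,\qquad S_2'=(ca+\bar a)S_3,\qquad S_3'=-aS_1-\bar aS_2.
\end{equation}
It preserves the form $\la S,S\ra=(S_1-cS_2)^2+(1-c^2)(S_2^2+S_3^2)$. Let $S^\pm$ be its solutions with $S^\pm(t_\pm)=(1,0,\mp1/\kappa)$. Both annihilate $P$, so $S^+\times S^-=e(c)P$ for a real entire function $e$.

System \eqref{line} is the symmetric square of
\begin{equation}\label{spin}
2\zeta_1'=(a+\lambda\bar a)\zeta_2,\qquad 2\zeta_2'=-(a+\bar a/\lambda)\zeta_1.
\end{equation}
The quotient $Y=\lambda\zeta_2/\zeta_1$ satisfies
\begin{equation}\label{ric}
Y'=-\tfrac12(\bar a+a/\lambda)(1+Y^2)-k\kappa a,\qquad k:=\frac{\lambda-1/\lambda}{2\kappa}.
\end{equation}
The \emph{product} of two solutions $\zeta,\tilde\zeta$ is the solution of \eqref{line} with $\xi:=g+\lambda b=\zeta_1\tilde\zeta_1$ and
\begin{equation}\label{prod}
h=\frac{\xi(Y+\tilde Y)}{2\lambda},\qquad \eta=\frac{\xi(1-Y\tilde Y)}{2\lambda},\qquad g=-\frac{\xi(1+Y\tilde Y)}{\lambda^2-1}.
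\end{equation}
It is null when $Y=\tilde Y$. The boundary condition at $t_\pm$ becomes $1+Y\tilde Y\pm k(Y+\tilde Y)=0$.

Consider now the following hypothesis.
\begin{enumerate}
\item[(H)] The roots of $q$ are $r_{2m}<\dots<r_1<-K$ and $r_0\ge K$. The sign of $g$ alternates on consecutive gaps. On each of $I_0=[r_1,-K)$, $I_j=[r_{2j+1},r_{2j}]$ and $I_m=(-\infty,r_{2m}]$, the numbers $\eta(t_+)$ and $\eta(t_-)$ have the same sign.
\end{enumerate}
For $c\in I_j$, the path $t\mapsto(\eta,h)$ avoids the origin and has both ends in one of the half-planes $\pm\eta>0$. So it has a winding number $n_j$. By \eqref{lead}, $n_m=0$.

\begin{lemma}\label{mom}
Assume {\rm(H)}, and let $w=\sqrt{(c^2-1)q}$ on the closed upper half-plane. There are integers $\ell_0=2n_0\pm1$, $\ell_1$ odd, and $\ell_2$ with $|\ell_2-\ell_1|\le1$, such that every real polynomial $\Phi$ of degree less than $m$ satisfies
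\begin{equation}\label{abel}
\Big(\sum_{j=0}^{m-1}2n_j\int_{I_j}+\ \ell_0\int_{-K}^{-1}+\ \ell_1\int_1^K+\ \ell_2\int_K^{r_0}\Big)\frac{\Phi\,dc}{w}=0.
\end{equation}
\end{lemma}

\begin{proof}
We have $\la S^\pm,S^\pm\ra=D/\kappa^2$, and the Gram identity gives $\la S^+,S^-\ra^2-D^2/\kappa^4=e^2w^2$. So there is a holomorphic function $\vartheta$ on the upper half-plane with
$$\exp(\pm i\vartheta)=-\kappa^2\big(\la S^+,S^-\ra\pm ew\big)/D.$$
Solutions of \eqref{adj} have exponential type in $\sqrt c$, so $\vartheta=O(|c|^{1/2})$. By Cauchy's theorem, $\int_\R\vartheta\Phi\,dc/w=0$. Take real parts. Where $w$ is imaginary, $\vartheta$ is real and there is no contribution. Where $w$ is real, ${\rm Re}\,\vartheta/\pi$ is an integer. This integer is odd at $c=\pm1$, where $\cos\vartheta=-1$, and it jumps by at most $1$ at $\pm K$. It remains to see that it equals $2n_j$ on $I_j$, after a change $\vartheta\mapsto\pm\vartheta+2\pi l$.

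For $c<-K$ the quadratic form $q$ is Lorentzian. The planes $\{h=\mu g\}$, $|\mu|\le\kappa$, are timelike. They have orthogonal bases $(0,1,0)$, $(1,-c,\mu)$, in which the coordinates are $(\eta,g)$. Follow \eqref{line} from $t_-$ to $t_+$. Then move the normalized basis from $\mu=\kappa$ back to $\mu=-\kappa$. Finally, apply the boost of the last plane that returns $P$ to $P(t_-)$. This boost exists and is continuous in $c$, by (H) and because $g\ne0$ on timelike vectors.

We obtain an element of the universal cover of $SO_0(2,1)$ that is continuous in $c$ and fixes $P(t_-)$. Its action on the normal of the plane $\{h=-\kappa g\}$ shows that its angle has cosine $\cos\vartheta$. On $I_j$ it is the product of $n_j$ full turns and an element of the one-parameter group fixing $P(t_-)$. So, across the gap between $I_j$ and $I_{j-1}$, it is a rotation whose angle goes from $2\pi n_j$ to $2\pi n_{j-1}$. Up to a fixed sign, the sine of this angle is ${\rm sign}(g)\,\kappa^2e|w|/D$. Both $g$ and $w/i$ alternate on consecutive gaps. Hence the angle is $\pm\vartheta$ modulo $2\pi$, with the same sign on all gaps.
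\end{proof}

\section{Annuli of nodoid type}

Let $\epsilon=1$, and consider either annulus of Proposition \ref{sym}. Now $t$ is the turning angle of $\Gamma$, and $\partial\Pi$ is convex. By Gauss--Bonnet,
\begin{equation}\label{turn}
t_+-t_-<\pi.
\end{equation}
The function $\chi=\la\psi,N\ra/2$ satisfies $\chi''+\chi=-a$, $\chi(t_\pm)=0$ and $\chi'(t_\pm)=\mp1/\kappa$. By \eqref{turn} it is positive and strictly concave inside the interval. Put its maximum at $t=0$, and write $\theta=t_+$. Then
\begin{equation}\label{mass}
\theta<\frac\pi2,\qquad\int_0^\theta\kappa a\cos t\,dt=\cos\theta,\qquad\int_0^\theta a\,dt\le\arctan\frac1\kappa<\frac1\kappa.
\end{equation}
The last estimate holds because $(1+\chi,\chi')$ turns with speed at least $a$. For any solution of \eqref{line},
\begin{equation}\label{J}
J:=g+\chi(g+b)+\chi'h\quad\text{satisfies}\quad J'=(1-c)\chi'(\bar ag+ab),\quad J(t_\pm)=g\mp h/\kappa.
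\end{equation}
The next lemma has a mirror version on $[t_-,0]$, in which $t,h,S_3,Y$ change sign.

\begin{lemma}\label{half}
Let $S=S^+$ and $c_*=\sqrt{1+2\kappa^2}$.
\begin{enumerate}
\item If $c<1$, then $S_3<0$ on $[0,\theta]$.
\item If $\lambda<-1$ and $0<Y(\theta)\le1$, then $Y$ is finite on $[0,\theta]$.
\item If $-K\le c<1$, then $S_1-cS_2>0$ at $t=0$. Also, the solution of \eqref{line} equal to $(0,1,0)$ at $\theta$ has $\eta(0)>0$.
\item Let $\lambda>1$ and $c\le c_*$, so that $0<k\le\sqrt2$. If $Y(\theta)\le1-k$, then $Y$ is finite on $[0,\theta]$. If $Y(\theta)=-1-\sqrt2$, then $Y(0)\le0$.
\item In the same range, $S_3(0)>0$ and $\lambda S_1(0)>S_2(0)$. A solution of \eqref{line} with $h=\kappa g<0$ and $\xi=0$ at $\theta$ has $\xi(0)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $S_3(t_0)=J(\theta)$ for the solution equal to $(0,0,1)$ at $t_0$. It satisfies
$$h(t)=\cos(t-t_0)+(1-c)\int_{t_0}^t\cos(t-t')(\bar ag+ab)\,dt',$$
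so $g,b,h>0$ after $t_0$. For $t_0<\theta$, \eqref{J} gives $J(\theta)<\chi'(t_0)\le0$.

(2) As $t$ decreases, \eqref{ric} shows that $\arctan Y$ increases at rate at most $1/2$, and that $\arctan(Y/|\lambda|)$ decreases at rate at most $a/2$. Now use $\theta<\pi/2$.

(3) Suppose $-1\le c<1$. Then $(S_1-cS_2)'=(1-c^2)aS_3\le0$. The given solution has $|\eta'|\le|h|\le\sqrt{1-\eta^2}$, so $\eta(0)\ge\cos\theta$.

Suppose $-K\le c<-1$. Then $\la S,S\ra\ge0$ prevents $S_1-cS_2$ from vanishing. The given solution is a product with $Y(\theta)=1$ and $\tilde Y(\theta)=-1$. As $|\lambda|\le\kappa+K$, \eqref{mass} gives $\frac12\int_0^\theta a\le\arctan(1/|\lambda|)$. The rates in (2) then show that $0\le Y<\infty$ and $-\infty<\tilde Y<0$. So $\eta$ does not vanish, by \eqref{prod}.

(4) Let $Y^0$ and $Y^\infty$ start at $t=0$ from $0$ and $+\infty$. It suffices to prove
\begin{equation}\label{YY}
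Y^\infty>1-k,\qquad Y^0\ge-\nu\quad\text{on }(0,\theta],\qquad\nu:=1+\sqrt2.
\end{equation}
Both functions decrease, and satisfy $Y'\ge-\frac12(1+Y^2)-k\kappa a$. Put $Z=Y^\infty+k\kappa\int_0^ta$. While $Z\ge1$ we have $|Y^\infty|\le Z$, and so $Z'\ge-\frac12(1+Z^2)$. Thus $Z\ge\cot(t/2)>1$, which gives the first bound.

By Sturm comparison, the second bound follows from
$$\mathcal Q(\phi):=\int_0^\theta\big(2\phi'^2-\tfrac12\phi^2\big)+\nu\phi(\theta)^2\ge\sqrt2\int_0^\theta\kappa a\phi^2\qquad\text{for all }\phi.$$
Put $x=\tan(t/2)$ and $x_0=\tan(\theta/2)<1$. The form $\mathcal Q$ is positive, and its Green function gives
$$\phi(t)^2\le\cos^2(t/2)\,(l-x)\,\mathcal Q(\phi),\qquad l=\frac{1+\nu x_0}{\nu-x_0}.$$
By \eqref{mass} we need $\sqrt2\cos\theta\,(l-x)\le1-x^2$ on $[0,x_0]$. By concavity it is enough to check the endpoints. At $x=x_0$ the inequality says $\sqrt2\le\nu-x_0$. At $x=0$ it follows from
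$$(1+x_0^2)(\nu-x_0)-\sqrt2(1-x_0^2)(1+\nu x_0)=(1-\nu x_0)^2(1+x_0/\nu).$$

(5) Take the solution equal to $(0,0,1)$ at $t=0$. We must show that $h<\kappa g$ at $\theta$. This solution is the product of $Y^0$ and $Y^\infty$. By \eqref{prod} and \eqref{YY}, $\eta>0$ on $(0,\theta]$ and $h$ changes sign at most once. If $h(\theta)\ge0$, then $g,b>0$, and \eqref{J} gives $J(\theta)>0$. The case $h(\theta)<0\le g(\theta)$ is clear. If $g(\theta)<0$, consider the last interval where $g<0$. There $h\le0$ and $h'=-(ca+\bar a)\eta+a(c^2-1)g<0$. So $|g(\theta)|<|h(\theta)|/\kappa$ by \eqref{mass}. This proves $S_3(0)>0$.

The null solutions annihilated by $S$ are given by the roots of
\begin{equation}\label{roots}
(\lambda S_1-S_2)Y^2-(\lambda^2-1)S_3Y+\lambda S_1-\lambda^2S_2=0.
\end{equation}
At $\theta$ these are $-k\pm\sqrt{k^2-1}$, which are non-real or at most $1-k$. So they stay finite, and $\lambda S_1-S_2$ stays positive.

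The last solution in the statement is a product with $Y(\theta)=\infty$ and $\tilde Y(\theta)=-k$. Both factors are finite on $[0,\theta)$, by \eqref{YY}. So $\xi\ne0$ there, and $\xi'(\theta)=(a+\lambda\bar a)h<0$.
\end{proof}

\begin{proposition}\label{nod}
Let $\Sigma$ be of nodoid type with a filling. Assume that $\cO$ is regular and $m\ge1$. Then $m=1$, the roots of $q$ satisfy $r_2<r_1<-K<K<r_0$, and $P(0,v)\in\cM_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: $c=1$.} Take either annulus of Proposition \ref{sym}. By \eqref{J}, $\int\chi'(\bar ag+ab)\,dt=0$ for $c\ne1$, and hence also for $c=1$. The primitives $\frac12(\kappa^{-2}-\chi^2-\chi'^2)$ of $a\chi'$ and $\chi-\frac12(\kappa^{-2}-\chi^2-\chi'^2)$ of $\bar a\chi'$ vanish at $t_\pm$ and are positive in between. Integrating by parts, we see that $h$ has zero mean against a positive weight. Also $h\not\equiv0$, since $P\ne0$. After multiplying $P$ by a sign, we therefore have at $c=1$
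$$h=h_1\sin(t-t_0),\qquad g+b=-h_1\cos(t-t_0),\qquad h_1>0,\quad t_-<t_0<t_+.$$
So $g(t_\pm)>0$, and $g+b<0$ at $t=0$. Wherever $g+b=0$, the relation $J=0$ gives $g=-\chi'h>0$. Thus $(g,b)$ avoids the ray $\{g+b=0,\ g\le0\}$.

\emph{Step 2: signs at $t=0$.} For $c\in[-K,c_*]\setminus\{1\}$ put $\hat S=S^+/|S_3^+|+S^-/|S_3^-|$ at $t=0$. By Lemma \ref{half}, the first two entries of $S^+\times S^-$ are a non-zero multiple of $(\hat S_2,-\hat S_1)$, and the factor is positive if $c<1$. By parts (3) and (5), and continuity at $c=1$,
\begin{equation}\label{mid}
\eta(0)<0\text{ and }e>0\text{ for }-K\le c<1,\qquad\xi(0)<0\text{ for }1\le c\le c_*.
\end{equation}

\emph{Step 3: $c>1$.} For $c\in[K,c_*]$, consider at $t=0$ the roots of \eqref{roots} for $S^+$ and for $S^-$. They bound two intervals, with positive and negative midpoint respectively. These intervals are points when $c=K$. Both contain $0$ or lie across it when $c=c_*$, by Lemma \ref{half}(4). At their first contact, the common endpoint defines a null solution that satisfies both boundary conditions, with $|Y(t_\pm)|>1$. As $S^+\times S^-\ne0$, this solution is $P$. So the first positive root $r_0$ of $q$ lies in $(K,c_*]$. There $\xi<0$ along $\Gamma$, and \eqref{prod} gives $g>0$ and $\eta>0$ at $t_\pm$.

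By \eqref{q} and regularity, the sign of $\eta(L,0)$ at any $c>K$ with $q(c)\ge0$ is constant on $\cO$. So the sign chosen in Step 1 was the same for both annuli. At $t_+$ we have
$$q=g^2(\rho-\nu_-)(\rho-\nu_+),\qquad\eta=g(c-\rho),\qquad\nu_\pm=c\pm\sqrt{c^2-K^2},$$
and $\rho(r_0)=\nu_-(r_0)$. For $c>K$, $\nu_-$ decreases and $\nu_+$ increases. The increasing annulus shows that $r_0$ is simple. Suppose $q$ had a next root. Up to that root $g>0$ for both annuli. At that root $\rho=\nu_+$ for the increasing one and $\rho=\nu_-$ for the decreasing one, so $\eta$ would have opposite signs. Hence $q<0$ and $g>0$ for $c>r_0$. In particular, no change of sign was needed in Step 1.

From now on take the increasing annulus. If $g(t_+)$ had a zero in $[1,r_0]$, there would be an interval on which $g(t_+)<0$ and $\rho$ sweeps out $\R$. At some point of it $\rho=1/\lambda$, that is, $\xi(t_+)=0$. Then Lemma \ref{half}(5) contradicts \eqref{mid}.

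\emph{Step 4: $c<1$.} Suppose $g(t_+)$ has a largest zero in $[-K,1)$. There $b>0$, because $\rho$ increases. Then Lemma \ref{half}(3) contradicts \eqref{mid}. So all $m$ poles of $\rho$ lie in $c<-K$.

At $c=-K$ the covector $S=S^-(t_+)$ is null, so $S_1-cS_2=\kappa(S_2^2+S_3^2)^{1/2}$. Also $\kappa eg=S_2\neq0$ and $\kappa e\eta=-(S_1-cS_2+\kappa S_3)$. Thus $\eta<0$, that is, $\rho(-K)>-K$. So after each pole $\rho$ crosses first $\nu_-$ and then $\nu_+$. This accounts for all $2m+1$ roots of $q$.

By Lemma \ref{half}(1), $(g,b)$ does not vanish on $[t_-,t_+]\times(-\infty,1)$. By Step 1 and \eqref{lead}, the Cauchy index of $-b/g$ on $(-\infty,1)$ is then the same at $t_-$ as at $t_+$. So $-b/g$ is also increasing with $m$ real poles at $t_-$, and the above applies there. This proves (H). At the left endpoint of each gap we have $\rho=\nu_-<c$ at both ends of $\Gamma$, so $|Y(t_\pm)|<1$. By Lemma \ref{half}(2), $Y$ is finite along $\Gamma$. Hence $n_j=0$ for $j\ge1$.

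\emph{Step 5.} Now \eqref{abel} integrates $\Phi$ against two non-zero measures, each of one sign. One is supported in $c\le-1$ and the other in $c\ge1$. This cannot vanish for both $\Phi=1$ and $\Phi=c$. So $m=1$.

Then $Z_{c_0}=-2\partial_v$ by \eqref{Q}, and $\cO$ consists of reparametrizations of $\Sigma$. The M\"obius functions $-b/g$ at $t_\pm$ agree at $r_0,r_1,r_2$. So $g$ and $b$ agree at the two ends of $\Gamma$, while $h$ changes sign. The map $h\mapsto-h$ reverses the $u$-flow. Therefore $h=0$ at $u=0$, that is, $P(0,0)\in\cM_0$.
\end{proof}

\begin{proposition}\label{reg}
If $\Sigma$ is of nodoid type and has a filling, then $\cO$ is regular.
\end{proposition}

\begin{proof}
We use induction on $m$. Suppose an element of $\cO$ vanishes at $c_1$, which is then a multiple root of $q$. Removing the common factor gives an annulus with a filling, the same $\cos p$, and smaller $m$. By induction and Proposition \ref{nod}, it has $m\le1$ and simple real roots. By \eqref{dp} and the Schwarz--Christoffel formula, $p$ maps the upper half-plane onto a quadrant with at most one slit. So the zeros of $1-\cos p$ are real, and $p$ is real on an interval around each multiple zero.

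By (O) and \eqref{dp} for the original annulus, $c_1$ is real and $q\ge0$ near $c_1$, with a zero of order exactly two. Also $|c_1|>K$, since otherwise \eqref{q} would force the original $P$ to vanish. The flows create no zeros in finite time. So along the orbit $\eta$ has one sign on a fixed interval around $c_1$, where $|\eta|\ge\sqrt q$. A limit polynomial with these properties cannot vanish at $c_1$.
\end{proof}

\section{Annuli of unduloid type}

Let $\epsilon=-1$, and let $\Sigma$ have a filling. The boundary curves have geodesic curvature $\frac12(1+X^{-2})>\frac12$ in $\mathbb S_R$, towards $W$. So $W$ consists of two convex disks $W_\pm$. For $\lambda=-1$, the field $P$ represents a constant vector $\ve$, and $\la\ve,e_1\ra=-\eta$. The next proof is a Krein signature argument, in the spirit of \cite{BJ}.

\begin{lemma}\label{krein}
Let $m\geq1$. The roots of $q$ are simple, with $r_{2m}<\dots<r_1<-K$ and $r_0\ge K$, and
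\begin{equation}\label{sum}
1/|r_1|+1/|r_2|<1/r_0.
\end{equation}
On both boundary curves, $\eta<0$ on $[r_1,-1]$ and $\eta$ changes sign across each gap. Moreover, $\pm\la\ve,x\ra>0$ for $x\in W_\pm$.
\end{lemma}

\begin{proof}
In this proof only, along a boundary curve put $2dt=(1/X+KX)dv$, $2a\,dt=dv/X$ and $\frac12(\lambda+1/\lambda)=-c/K$. By \eqref{bd}, $(g,b/K,f)$ solves \eqref{adj} with $-c/K$ in place of $c$. So the trace $\Delta$ of the monodromy of \eqref{spin} is $\pm2\cos(p/2)$. It is entire in $c$, of order at most $1/2$. The period in $t$ is the total geodesic curvature plus $(K-1)/2$ times the length. By convexity it is less than $2\pi+2\pi(K-1)/\kappa<4\pi$.

On linear combinations of the triples $(\zeta_1,\zeta_2,\zeta_3=\lambda\zeta_2)$ given by periodic solutions, or by antiperiodic ones, consider the Hermitian form
$$\mathcal I=\oint a|\zeta_2|^2+\bar a|\zeta_3|^2-|\zeta_1|^2=\oint4|\zeta_1'|^2-|\zeta_1|^2+a\bar a|\zeta_2-\zeta_3|^2.$$
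By Wirtinger's inequality, a subspace where $\mathcal I\le0$ has dimension at most $1$ in the periodic case, and at most $2$ in the antiperiodic case. Split $\mathcal I=\mathcal I_1+\mathcal I_2$ with $\mathcal I_1=\oint a(|\zeta_2|^2-|\zeta_1|^2)$. For eigenvectors with eigenvalues $\lambda$ and $\lambda'$, integration by parts gives $\lambda\mathcal I_1+\mathcal I_2=0=\overline{\lambda'}\,\mathcal I_1+\mathcal I_2$. So they are orthogonal unless $\lambda=\overline{\lambda'}$.

The map $\zeta\mapsto(\zeta_2,-\zeta_1)$ sends $\lambda$ to $1/\lambda$, and for real $\lambda$ it multiplies $\mathcal I$ by $1/\lambda$. If $|\lambda|=1$, eigenspaces are two-dimensional. We draw three consequences.
\begin{itemize}
\item A non-real eigenvalue, together with $1/\bar\lambda$, yields a null plane. So does $\lambda=1$. There is one such plane at $c=-1$, where the holonomy is trivial. It must be antiperiodic, and no other zero of $\Delta^2-4$ is non-real or in $[-K,K)$.
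\item For $c<-K$, that is, for $\lambda>0$, all eigenvectors have $\mathcal I>0$.
\item The eigenvectors with $\lambda<0$ are periodic and span at most a plane, on which $\mathcal I$ is non-degenerate.
\end{itemize}
At a real eigenvalue, the $\lambda$-derivative of the monodromy, seen as a quadratic form on the eigenspace, is a non-zero multiple of $\mathcal I$. So the order of the zero in $\lambda$ equals the dimension of the eigenspace. Hence $\Delta^2-4$ has just one zero $r_0$ in $[K,\infty)$. It is a zero of $\Delta-2$, and it is simple in $c$. By (O), all roots of $q$ are real and simple.

We have $\Delta'(-1)=0$. Hadamard's factorization of $\Delta-2$ gives $1/(r_0+1)=\sum1/(|z_i|-1)$, where $z_1\ge z_2\ge\cdots$ are its other zeros. As $\Delta-2$ has only real zeros, it has no negative local maximum. So $\Delta+2$ has no zero in $[z_2,-1)$. Thus $|r_i|\ge|z_i|$ for $i=1,2$, and \eqref{sum} follows.

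At a root $r_j<-K$ take $\lambda>1$. Up to a common sign, $2g=\zeta_1^2-\zeta_2^2$ and $\eta<0$, where $\zeta$ is a real eigenvector. Since $\mathcal I_1=\mathcal I/(1-\lambda)<0$, we get $\eta\cK<0$ at $r_j$. The $m$ zeros of $\cK$ lie one in each gap. So $\cK(-1)>0$, $\eta(r_1)<0$, and $\eta$ changes sign across each gap.

As the holonomy is trivial at $c=-1$, the vector $\ve$ is parallel to the axis of its $c$-derivative. In the orthonormal frame $\vb$, $(\va-c\vb)/\sqrt D$, $\va\times\vb/\sqrt D$ we have $2\vw=(1/X-cX,-\sqrt DX,0)\,dv$. Differentiating, we see that this axis is $\oint(e_1-N/\mu)X\,dv$. Since $\oint de_2=0$, this equals $2\mathbf F/\mu$, where $\mathbf F=\oint N\,dv/(2X)$. By convexity, $\la\mathbf F,x\ra>0$ on the disk bounded by the curve. Also $\la\ve,\mathbf F\ra=\mu\cK(-1)$, with $\mu=\pm\kappa$. This proves the last claim, and shows that $\eta(-1)<0$.

The polynomial $\eta=Xc^{m+1}+\cdots$ thus has one zero in $(-1,\infty)$ and $m$ zeros in the gaps. So it has none in $[r_1,-1]$.
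\end{proof}

In particular, $\cO$ is regular. We next use Alexandrov reflection inside a filling, as in \cite{KKS}.

\begin{lemma}\label{loop}
For the annuli of Proposition \ref{sym}, $n_0=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{krein} we can compute $n_0$ at $c=-1$. Up to sign, it is the net number of times that the tangent of $\Gamma$ points in the direction $-\ve$. Perturb $\ve$ within the symmetry plane to a generic direction, and let $x_3=\la\ve,x\ra$.

Since $\partial\Omega$ is mean convex with convex edges, the sets $\{x_3>l\}\subset\Omega$ change only by cells of dimension $0$ and $1$ as $l$ decreases. Since $\partial\Omega$ is a sphere, $\Omega$ is a ball and all components of these sets are simply connected. Then $\Pi$ is a disk, with two boundary arcs $\Lambda_\pm\subset W_\pm$. The components of the level sets of $x_3|_\Pi$ form a finite tree. We claim that $x_3$ increases along the shortest path in this tree from $\Lambda_-$ to $\Lambda_+$.

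Suppose not. The path starts in $x_3<0$ and ends in $x_3>0$. So it has an interior local maximum at a level $l_0\ge0$, or an interior local minimum at a level $l_0\le0$. By symmetry assume the former. Then there is a point $x_0\in\partial\Pi\cap{\rm int}\,\Sigma$ at level $l_0$ where $N$ points straight up, and the component of $\Pi\cap\{x_3>l_0\}$ above $x_0$ misses $\Lambda_\pm$.

Let $U$ be the component of $\Omega\cap\{x_3>l_0\}$ above $x_0$. It is symmetric and simply connected, so $U\cap\Pi$ is connected. The set $W\cap\{x_3>l_0\}$ is convex and symmetric, so it meets $\Lambda_+$ unless it is empty. Hence $U$ misses $W$.

By Blaschke's rolling theorem on $\mathbb S_R$, the disk $W_\pm$ lies in each closed ball of radius $2$ centered at $x+2N(x)$, $x\in\partial W_\pm$. Attach to $\Omega$ along $W_\pm$ the part of the intersection of these balls that lies outside $\mathbb S_R$. Call the result $\hat\Omega$. A surface in $\hat\Omega$ that touches $\partial\hat\Omega\setminus{\rm int}\,\Sigma$ at an interior point has both principal curvatures at least $1/2$ there. This is impossible for a copy of $\Sigma$, which has $H=1/2$ and no umbilics.

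Now reflect $U\cap\{x_3>l\}$ along vertical segments in $\hat\Omega$, and let $l$ decrease to $l_0$. A first contact can occur only on ${\rm int}\,\Sigma$. By the maximum principle and the previous paragraph, $\Sigma$ would then contain a closed surface. So there is no contact. In the limit, the vertical segment above $x_0$ reflects to a segment of $\hat\Omega$ below $x_0$. This is absurd, and the claim follows.

So $\Lambda_-$ and $\Lambda_+$ are joined in $\Pi$ by an embedded arc whose tangent never points in the direction $-\ve$. This arc is isotopic to $\Gamma$ through arcs transverse to $\Lambda_\pm$. The end tangents of such arcs never point in that direction, because $\pm x_3>0$ on $W_\pm$. Hence $n_0=0$.
\end{proof}

\begin{proposition}\label{und}
An annulus of unduloid type with a filling is rotational.
\end{proposition}

\begin{proof}
Suppose $m\ge1$, and take the decreasing annulus. Then $\eta/g=c-\rho$ increases, so the zeros of $g$ and $\eta$ interlace. Together with Lemma \ref{krein}, this gives (H).

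Choose $\Phi\ne0$ of degree less than $m$ with $\int_{I_j}\Phi\,dc/w=0$ for $1\le j<m$. It has one zero $x_j$ in each of these intervals. So on $(r_1,r_0)$ the function $|\Phi/w|$ is a constant multiple of
$$\frac1{\sqrt{|c^2-1|(r_0-c)(c-r_1)(c-r_2)}}\ \prod_{j=1}^{m-1}\frac{c-x_j}{\sqrt{(c-r_{2j+1})(c-r_{2j+2})}}.$$
Each factor of the product increases. For $1<c<K$, the first factor is larger at $c$ than at $-c$, by \eqref{sum} and the superadditivity of ${\rm artanh}$. Thus $\int_1^K|\Phi/w|>\int_{-K}^{-1}|\Phi/w|$. But $n_0=0$, so $|\ell_0|=1\le|\ell_1|$, and also $\ell_1\ell_2\ge0$. This contradicts \eqref{abel}.
\end{proof}

\section{The period problem and the free boundary condition}

We return to the surfaces of Section 2, and write $E=AB$ and $F=C^2(1+C^2)$. For $\mu=0$ and $m=1$, integrating \eqref{bd} gives
$$g=Xc+1/X+k_1,\qquad b=-c/X-X+k_2,\qquad f=-2\omega_v,$$
with constants $k_1,k_2$. Then $q(\pm1)=(k_1\pm k_2)^2$. If $q_2$ is the coefficient of $c^2$ in $q$, we also get
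\begin{equation}\label{m1}
4X_v^2=-X^4+2k_2X^3-q_2X^2-2k_1X-1.
\end{equation}
Comparison with \eqref{quartic} yields
\begin{equation}\label{q1}
q=2(r_0-c)G(c),\qquad r_0=1+2C^2,\qquad G(c)=(c+E)^2-(A^2-1)(B^2-1).
\end{equation}
Let $r_2\le r_1$ be the roots of $G$. Over one period $2\sigma$ we have $\cK=\sigma(c-c_0)$, where $c_0$ is the mean of $c$ on $[r_2,r_1]$ against the weight $|q|^{-1/2}$.

\begin{lemma}\label{per}
$|\Per|$ is the mass of $[1,r_0]$ for the probability measure on $[r_1,r_0]$ proportional to $(c-c_0)\,dc/\sqrt q$. Moreover,
\begin{equation}\label{perb}
\tan^2\frac{\pi\Per}2>\frac{4C^2(1+C^2+E)}{(A+B)^2},\qquad\Per^2\le\frac{r_0-1}{r_0-r_1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{dp} and (F1), $\int_{r_1}^{r_0}dp\in2\pi\Z$ and $\int_1^{r_0}dp\in\pm2\pi\Per+2\pi\Z$. For $\alpha=1$ these integrals equal $2\pi$ and $2\pi|\Per|$. The first claim follows by analyticity.

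Let $\delta=(r_1-r_2)/2$. Relative to the arcsine law on the gap, $c_0$ is the mean for the weight $(r_0-c)^{-1/2}$. Comparing with the weights $1$ and $(r_0-c)^{-1}$ gives $0\le c_0+E\le\delta^2/(r_0+E)$.

The density of our measure relative to $d\arcsin\sqrt{G/G(r_0)}$ is proportional to $\frac{c-c_0}{c+E}\sqrt{r_0+c+2E}$, which increases. So $\frac\pi2|\Per|>\arccos\sqrt{G(1)/G(r_0)}$, and this is the first inequality. The density relative to $dc/\sqrt{r_0-c}$ is proportional to $(c-c_0)/\sqrt G$, which does not increase on $(r_1,r_0]$. This gives the second.
\end{proof}

Put $h_0=y'(0)^2-z'(0)^2=E(1+C^2)-(A+B)^2/4$. If $\Per=-1/n$ and $h_0>0$, then \eqref{perb} gives
\begin{equation}\label{EF}
4C^2(1+C^2+E)<(A+B)^2<4E(1+C^2),\quad\text{hence}\quad E>F,\quad y'(0)>F.
\end{equation}
Now let $(\alpha,\beta,\gamma)\in\cS_n$. By (F3), $z>0$ on $(0,u^*]$. So $z/y$ increases from $\varsigma=z'(0)/y'(0)$ to $1$, and $h_0>0$. For the rest of the paper, let
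$$k=\sqrt{E-C^2},\qquad y_0=y'(0)/k,\qquad\tau=k^2(1-\varsigma^2).$$

\begin{lemma}\label{est}
On $\cS_n$ we have $h_0<F$ and
\begin{equation}\label{sig}
\frac1{E+C^2+1}\le1-\varsigma^2\le\frac1{k^2+1/2},\qquad R^2\le\frac1F-\frac{1-\tau}{E(1+C^2)}+\frac\tau{k^4}.
\end{equation}
\end{lemma}

\begin{proof}
By (F2), $\hat y=-y\hat c_3$ is the even solution of $\hat y''=-V\hat y$ with $\hat y(0)=1$. Its first zero is $u^*$. Wronskians give
$$y(u^*)|\hat y'(u^*)|=y'(0),\qquad y'(0)-z'(0)=\int_0^{u^*}z\hat y.$$
On $[0,u^*]$ we have $k^2\le V\le E+C^2$. Sturm comparison with the upper bound gives $1/\varsigma\ge1+1/(2E+2C^2)$, and hence the first inequality.

Comparison with the lower bound gives $\varsigma^{-2}\le\sin^2(\pi\sqrt x/2)/x$, where $x=1-k^{-2}$. The second inequality is trivial unless $|x|<1$. In that case write
$$\cos(\pi\sqrt x/2)=(1-x)\Psi,\qquad\Psi=\prod_{j\ge1}\big(1-x/(2j+1)^2\big).$$
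Since $\sum_{j\ge1}(2j+1)^{-2}<1/4$, the number $(1+x)\Psi^2-1$ has the sign of $x$. Thus $\varsigma^{-2}\le(3-x)/(1+x)$, which is the second inequality. In particular, $\tau<1$.

From $h_0=\tau y_0^2$ and $k^2y_0^2=EF-C^2h_0$ we get
\begin{equation}\label{y0}
y_0^2=\frac{EF}{k^2+\tau C^2},\qquad F-h_0\ge\frac{F(1-\tau)k^2}E>0.
\end{equation}
Finally, $y\le y_0\sin ku$ and $\hat y\le\cos ku$. So $V\le k^2+2(1-\varsigma^2)y_0^2(1-\hat y^2)$, and
$$\hat y'(u^*)^2=\int V\,d(1-\hat y^2)\le k^2+(1-\varsigma^2)y_0^2.$$
Hence $R^2\le y_0^{-2}+\tau/k^4$, which is the last inequality.
\end{proof}

\begin{lemma}\label{lim}
Along any sequence in $\cS_n$ with $\alpha\to\infty$, $\limsup R/2\le\cot(\pi/n)$.
\end{lemma}

\begin{proof}
By \eqref{EF}, $k\to\infty$, so $R^2\le1/F+o(1)$. This suffices if $C\to\infty$, so assume that $C$ converges. The value $G(-r_0)=4(F-h_0)$ is bounded and $r_2\to-\infty$. Hence $r_1+r_0\to0$. The normalized weight that defines $c_0$ gives vanishing mass to bounded sets, so $c_0\to-\infty$. The measure of Lemma \ref{per} thus tends to the arcsine law on $[-r_0,r_0]$. In the limit $\cos(\pi/n)=1/r_0$. So $n\geq3$ and $4F=r_0^2-1=\tan^2(\pi/n)$.
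\end{proof}

\begin{lemma}\label{two}
On $\cS_2$ we have $R^2<4/3$.
\end{lemma}

\begin{proof}
As $2E\ge1+E\ge A+B$, \eqref{EF} gives $E>2C^2$. If $E\le r_0$, then $B/A\le E$ would give $\varsigma^2\le(E-1)/(E+1)$, and \eqref{sig} would give $E\le2C^2$. So $E>r_0$. Since $G(-r_0)>0$, it follows that $r_1<-r_0$. By \eqref{perb} and \eqref{y0},
$$2C^2-1\ge\frac{-r_0-r_1}2=\frac{G(-r_0)}{2(-r_0-r_2)}\ge\frac{F-h_0}{E-r_0}\ge\frac{F(1-\tau)}{k^2-1}.$$
In the last step we used $E(E-r_0)\le k^2(k^2-1)$.

Put $w_1=1+2C^2/3$ and $w_2=1/(1+C^2)$. We have $4/3-1/F=w_1(2C^2-1)/F$, and $\tau\le2k^2(1-\tau)$ by \eqref{sig}. So
$$R^2\le\frac43-(1-\tau)\Big(\frac{w_1}{k^2-1}+\frac{w_2}{k^2+C^2}-\frac2{k^2}\Big).$$
By convexity the bracket is at least $(w_1+w_2-2)k^{-2}+(w_1-w_2C^2)k^{-4}$. This is positive, because $C^2>1/2$ implies $w_1+w_2>2$.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}

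\subsection{The classification}
Let $\Sigma$ be embedded and not rotational. By Propositions \ref{nod}, \ref{reg} and \ref{und}, it is of nodoid type, $m=1$ and $P(0,v)\in\cM_0$. So along $u=0$ we have $\omega_u=0$, and $X$ is a non-constant periodic solution of \eqref{m1}. Write its extreme values as $1/(\alpha\gamma)$ and $\alpha/\gamma$, with $\alpha>1$ and $\gamma>0$. Then \eqref{m1} takes the form \eqref{quartic} for some real $B$. By \eqref{q1} and the position of the roots of $q$, we have $B>1$ and $\gamma\ne1$.

The construction of Section 2, together with (F2) and \eqref{vert}, applies unchanged if $\gamma<1$. By uniqueness in the Cauchy problem, $\Sigma$ is the part $|u|\le L$ of the resulting surface. The boundary condition gives $y(L)=z(L)=1/R$.

By \eqref{turn} and symmetry, $\la e_1,\vk\ra>0$ along $\Gamma$. At a first positive zero of $y$, \eqref{vert} would give the opposite sign. So $y>0$ on $(0,L]$. Hence $\gamma>1$ and $L<u_1$. The two boundary spheres coincide, so $L=u^*$. Finally, the curve $u=0$ is simple and covers some number $n$ of periods. So $n\Per=-1$, and $(\alpha,\beta,\gamma)\in\cS_n$.

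\subsection{Embeddedness}
Let $(\alpha,\beta,\gamma)\in\cS_n$. By (F2), $y\la\psi,e_1\ra=1-\hat y\la e_1,\vk\ra$. This is positive on $(0,u^*]$, because $0\le\hat y<1$ there. So the interior of the annulus lies in the open ball.

Letting $u\to0$ in (F2) and \eqref{vert} gives
$$y'(0)\la\psi,N\ra=\cosh\omega-y'(0)+z'(0)\qquad\text{on }u=0.$$
This is positive, since $y'(0)-z'(0)<h_0/y'(0)<1$ by \eqref{EF} and Lemma \ref{est}. The curve $u=0$ has rotation index $-1$, so it is a star-shaped Jordan curve.

By \eqref{vert}, $\la N,\vk\ra<0$ for $0<u\le u^*$. So the vertical projection of the upper half is a local diffeomorphism, and the projected boundary curve also has rotation index $-1$. Its polar angle is strictly monotone, because $\la\vk\times\psi,e_2\ra=\pm R\la N,\vk\ra$. It is therefore a Jordan curve. Counting preimages by winding numbers, we see that the upper half is a graph.

Along the convex planar curve $v=0$, the turning angle $t$ stays below $\pi$, and
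$$\la\psi,N\ra=\la\psi,N\ra(0,0)\cos t-\int_0^t\sin(t-t')\,\frac{ds}{dt'}\,dt'.$$
This vanishes at $u^*$, so there $t<\pi/2$ and $x_3>0$. By \eqref{vert}, along the boundary $x_3$ is an increasing function of $X$, which is least at $v=0$. Since $\Delta x_3=\la N,\vk\ra<0$, we get $x_3>0$ for all $0<u\le u^*$. So the two halves meet only along $u=0$. This completes the proof of Theorem \ref{A}.

\subsection{The range of the mean curvature}
By Theorem \ref{A}, $\mathcal H_n$ is the set of values of $R/2$ on $\cS_n\cap\{\alpha>1\}$. By \eqref{perb} and \eqref{EF}, $\tan^2(\pi/2n)>C^2/(1+C^2)$. With (F4) this gives
$$R/2\ge1/(2\sqrt F)>\cot(\pi/n).$$

Fix $\alpha_0>1$, and parametrize $\{\Per=-1/n,\ \alpha\le\alpha_0\}$ by $(\alpha,\beta)$. The continuous function $z(u^*)-y(u^*)$ is negative for $\beta\le\alpha$. If $h_0>0$, then \eqref{EF} gives $(A+B)^2<4E(1+\sqrt E)$, which fails for large $\beta$. So for large $\beta$ we have $z'(0)\ge y'(0)$, and the function is positive because $z/y$ increases. Hence $\cS_n\cap\{\alpha\le\alpha_0\}$ is compact, and contains a continuum that joins $\alpha=1$ to $\alpha=\alpha_0$.

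Compactness and Lemmas \ref{lim} and \ref{two} give the constant $H_*$. By Lemma \ref{lim}, $\mathcal H_n$ contains every number strictly between $\cot(\pi/n)$ and the minimum of $R/2$ on $\cS_n\cap\{\alpha=1\}$.

It remains to estimate this minimum. For $\alpha=1$ put $M=n^2-1$ and $x=C^{-2}$. By (F1), $B+1=2MC^2$. The first inequality in \eqref{sig} becomes $(1-x/M)^2(1+x)\le1-x/(2M+1)$, that is,
$$\Big(x-M+\frac12\Big)^2\le M+\frac14-\frac{M^2}{2M+1}<\frac{n^2}2.$$
So $x>n^2-\frac32-n/\sqrt2$, while $R/2\ge x/(2\sqrt{1+x})$. For $n=2$ this gives $R/2>3/8$. For $n\ge3$ we have $\sqrt{1+x}>n-\frac12$, and so $R/2>(n-1)/2$.

Finally, $(n-1)/2\ge\cot\frac\pi{n+1}$ for $n\ge3$. So the intervals with $n\geq3$ cover $(1/\sqrt3,\infty)$. This proves Theorem \ref{B}.

\section{Discussion of the results}

Theorem \ref{B} shows that, for large $H$, there are at least $(\pi-2)H-O(1)$ non-congruent non-rotational embedded annuli with mean curvature $H$. The rotational ones are the only embedded annuli whose boundary curves belong to the larger principal curvature, by Proposition \ref{und}. This confirms an expectation stated in \cite{CFM}.

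We have not determined the best value of $H_*$, nor the exact number of annuli for a given $H$. Both would follow if each $\cS_n$ were a single arc along which $H$ decreases. We do not know whether this is so. The classification for contact angles other than $\pi/2$ is also not treated here.

\begin{thebibliography}{CFM3}
\bibitem[AL]{AL} B. Andrews, H. Li, Embedded constant mean curvature tori in the three-sphere, \emph{J. Differential Geom.} 99 (2015).
\bibitem[B]{B} S. Brendle, Embedded minimal tori in $S^3$ and the Lawson conjecture, \emph{Acta Math.} 211 (2013).
\bibitem[BJ]{BJ} J. Bronski, M. Johnson, Krein signatures for the Faddeev--Takhtajan eigenvalue problem, \emph{Comm. Math. Phys.} 288 (2009).
\bibitem[BFPP]{BFPP} F. Burstall, D. Ferus, F. Pedit, U. Pinkall, Harmonic tori in symmetric spaces and commuting Hamiltonian systems on loop algebras, \emph{Ann. of Math.} 138 (1993).
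\bibitem[CFM]{CFM} A. Cerezo, I. Fern\'andez, P. Mira, Annular solutions to the partitioning problem in a ball, arXiv:2212.07986.
\bibitem[CFM2]{CFM2} A. Cerezo, I. Fern\'andez, P. Mira, Free boundary CMC annuli in spherical and hyperbolic balls, arXiv:2403.04595.
\bibitem[CFM3]{CFM3} A. Cerezo, I. Fern\'andez, P. Mira, On the classification of Serrin planar domains, arXiv:2601.09649.
\bibitem[FHM]{FHM} I. Fern\'andez, L. Hauswirth, P. Mira, Free boundary minimal annuli immersed in the unit ball, arXiv:2208.14998.
\bibitem[HKS]{HKS} L. Hauswirth, M. Kilian, M. U. Schmidt, Mean-convex Alexandrov embedded constant mean curvature tori in the 3-sphere, \emph{Proc. Lond. Math. Soc.} 112 (2016).
\bibitem[KS]{KS} M. Kilian, G. Smith, On the elliptic sinh-Gordon equation with Durham boundary conditions, arXiv:2003.11501.
\bibitem[KKS]{KKS} N. Korevaar, R. Kusner, B. Solomon, The structure of complete embedded surfaces with constant mean curvature, \emph{J. Differential Geom.} 30 (1989).
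\bibitem[LS]{LS} E. Lang, C. Scharrer, Delaunay surfaces with free boundary on the unit 2-sphere, arXiv:2608.15387.
\bibitem[N]{N} J. C. C. Nitsche, Stationary partitioning of convex bodies, \emph{Arch. Rational Mech. Anal.} 89 (1985).
\bibitem[PZ]{PZ} D. Parise, J. J. Zhu, Uniqueness of free boundary minimal annuli, arXiv:2609.17512.
\bibitem[PS]{PS} U. Pinkall, I. Sterling, On the classification of constant mean curvature tori, \emph{Ann. of Math.} 130 (1989).
\bibitem[S]{S} G. Smith, On the elliptic sinh-Gordon equation with integrable boundary conditions II, arXiv:2412.07896.
\bibitem[W1]{W1} H. C. Wente, Constant mean curvature immersions of Enneper type, \emph{Mem. Amer. Math. Soc.} 478 (1992).
\bibitem[W2]{W2} H. C. Wente, Tubular capillary surfaces in a convex body, in \emph{Advances in Geometric Analysis and Continuum Mechanics}, International Press, 1995.
\end{thebibliography}
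\end{document}
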